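# The repulsive-core singularity and the asymptotics of the cluster expansion above six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the cluster expansion of a translation invariant repulsive gas, on the lattice or in the continuum, behaves at its radius of convergence $R$. Suppose that the random walk generated by the Mayer function has a small triangle diagram. Then the correlations are uniformly bounded on the closed disc and the pressure has a singularity of order $3/2$ at fugacity $-R$. This is the mean-field case of the universality predicted by Lai and Fisher. If the square diagram is small too, then the modulus of the $n$-th Mayer coefficient is asymptotic to a constant times $n^{-5/2}R^{-n}$. Both results hold for the hardcore gas on $\mathbb Z^d$ with $d$ large. At high temperature they hold for every bounded integrable repulsive potential, in dimensions $d>6$ and $d>8$ respectively. The key technique is a lace expansion for a self-repelling walk derived from the pinned series.

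**Keywords:** cluster expansion, abstract polymer system, hardcore gas, repulsive-core singularity, lace expansion

## 1 Introduction

The radius of convergence of the cluster expansion of a repulsive gas is set by a singularity at negative fugacity. The conditions of Kotecký & Preiss [17], Dobrushin [11], Fernández & Procacci [12] and Temmel [26] keep the fugacity inside this radius. They give no information about the singularity.

Poland [22] and Baram & Luban [1] observed that the exponent of the singularity appears to depend only on the dimension. Lai & Fisher [18] and Park & Fisher [20] identified it with the Yang–Lee edge by numerical and field-theoretic arguments. This predicts a singularity of order $3/2$ in the pressure above six dimensions. Series data on $\mathbb Z^d$ are analysed in [8], and [9] is a survey.

We prove this prediction for every repulsive gas for which one explicit integral of the Mayer function is small. Under a slightly stronger condition we obtain the exact asymptotics of the terms of the cluster expansion.

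The key observation is that the derivative of the pinned series is the generating function of a self-repelling walk. Its steps are weighted by pinned series in an environment depleted by its past. A second use of the same representation expresses the self-interaction through the two-point function of the walk. This closes a lace expansion whose diagrams are ladders.

For an abstract polymer system, $R$ is Shearer's optimal threshold in the Lovász Local Lemma [23, 24]. It is also the largest density of a one-dependent hardcore process [16]. For $\mathbb Z^d$, the bounds on $R$ in [16, 23] differ asymptotically by a factor of two. We show that $R\sim 1/(2ed)$.

The remainder of this section fixes the notation. Section 2 states and discusses the results. Section 3 introduces the walk, section 4 expands it and section 5 estimates the resulting ladders. Section 6 completes the proofs.

### 1.1 Setup and notation

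The polymer space $\mathcal P$ is $\mathbb Z^d$ with counting measure or $\mathbb R^d$ with Lebesgue measure. The *Mayer function* $f:\mathcal P\to[0,1]$ is even and Borel, with $C:=\int f\in\,]0,\infty[$. We write $f_x(y):=f(y-x)$ and $D:=f/C$.

A pair potential $\phi\ge0$ at temperature $T$ gives $f=1-e^{-\phi/T}$. If $\mathcal P=\mathbb Z^d$ and $f$ is the indicator of a finite set containing $0$, then we have an abstract polymer system. For a bounded fugacity $z$ with bounded support, the *partition function* is
$$\Xi(z):=\sum_{n\ge0}\frac1{n!}\int\prod_{i<j}\bigl(1-f(x_i-x_j)\bigr)\prod_{i=1}^n z(x_i)\,dx_i .$$

Most quantities below are formal power series in a variable $\rho$. We write $a\preceq b$ if $b-a$ has non-negative coefficients. The constants in $\lesssim$ and $O(\cdot)$ are absolute, unless stated otherwise.

### 1.2 Cluster expansion and the worst case

The *Ursell function* $\mathfrak u(x_1,\dots,x_n)$ is the sum of $\prod_{ij}(-f(x_i-x_j))$ over the connected graphs on $\{1,\dots,n\}$. It has sign $(-1)^{n-1}$. Its modulus is at most the sum of $\prod_{ij} f(x_i-x_j)$ over trees [13, 21]. The *pressure* is
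$$p(z):=\sum_{n\ge1}b_nz^n,\qquad b_n:=\frac1{n!}\int\mathfrak u(0,x_2,\dots,x_n)\,dx_2\cdots dx_n .$$
Its radius of convergence $R$ satisfies $1/e\le CR\le1$ [13]. Because the signs alternate, the worst case is $z=-\rho$ with $\rho>0$.

### 1.3 Key quantities and identities

For a bounded Borel function $h$, the *pinned series* is
$$\Psi_x(h):=\sum_{n\ge0}\frac{\rho^n}{n!}\int|\mathfrak u(x,x_1,\dots,x_n)|\prod_{i=1}^n h(x_i)\,dx_i .$$
By the tree bound, each coefficient is a bounded polynomial functional of $h$. We write $\partial_g$ for the derivative with respect to $h$ in direction $g$. An *environment* is a function $h$ with values in $[0,1]$. For environments,
$$h\le h'\ \Rightarrow\ \Psi_x(h)\preceq\Psi_x(h'). \tag{1}$$

If $h$ has bounded support, then $\rho\Psi_x(h)$ is the functional derivative of $-\log\Xi(-\rho h)$ at $x$. Moreover, $\Psi_x(h)=\Xi(-\rho h(1-f_x))/\Xi(-\rho h)$ is the reduced correlation. Interpolating between the numerator and the denominator gives the *fundamental identity*
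$$\log\Psi_x(h)=\int_0^1ds\int dy\ \rho f_x(y)\,h(y)\,\Psi_y\bigl(h(1-sf_x)\bigr). \tag{2}$$
It extends to all bounded $h$ by dominated convergence. Closely related recursions appear in [19, 23].

Let $\Psi:=\Psi_0(1)$. The *density* $\mu$, taken with positive sign, and the *susceptibility* $\chi$ are
$$\mu:=\rho\Psi=\sum_{n\ge1}n|b_n|\rho^n,\qquad \chi:=\frac{\rho\mu'}{\mu}.$$
The *two-point function* is the measure $G$ defined by $\int g\,dG=g(0)+\partial_g\log\Psi_0(1)$. Its total mass is $\chi$.

## 2 The singularity

### 2.1 What is known

In the published literature, the exponent has been derived only in solvable cases. These include one dimension, regular trees [23, 24] and Baxter's hard h�exagons [2]. Brydges & Imbrie [6] identify continuum gases with continuum branched polymers in two more dimensions. Hara & Slade [14, 15] prove mean-field behaviour for lattice trees in high dimensions. These two results do not combine, because lattice trees lack the reduction identity.

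The extended version of [26] computes a diverging derivative at the boundary of the admissible parameters of a regular tree. It expresses the belief that such a breakdown occurs all along the boundary. This leads to three questions.

**Question 1.** Do uniform bounds survive at $|z|=R$, and what diverges there?

**Question 2.** Does the singularity have the predicted universal form?

**Question 3.** What are the asymptotics of $b_n$?

### 2.2 The new theorems

The first result needs no assumption.

**Theorem 4.** *For every Mayer function and all $0<\rho<R$,*
$$\chi(\rho)\ge\bigl(2\log(R/\rho)\bigr)^{-1/2}.$$

Let $\hat D(k):=\int D(x)\cos(k\cdot x)\,dx$. Define
$$\beta_m:=C\int\frac{|\hat D(k)|^3}{(1-\hat D(k))^m}\,\frac{dk}{(2\pi)^d},$$
where $k$ ranges over $[-\pi,\pi]^d$ or $\mathbb R^d$. We call $\beta_3$ the *triangle* and $\beta_4$ the *square*. Note that $\beta_3\le2\beta_4$.

**Theorem 5.** *There is an absolute constant $\beta_*>0$ such that $\beta_3\le\beta_*$ implies the following.*

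1. *The numbers $eCR$, $C\mu(R)$ and $\Psi(R)/e$ all equal $1+O(\beta_3)$. In particular, for all fugacities with $|z|\le R$, we have $\Xi(z)\neq0$ and $|\Xi(z(1-f_x))/\Xi(z)|\le e+O(\beta_3)$.*
2. *For all $\rho<R$ and all $k$,*
$$\hat G(k)^{-1}=\chi^{-1}+\bigl(C\mu+O(\sqrt{\beta_3})\bigr)\bigl(1-\hat D(k)\bigr).$$
3. *There is a constant $A=1+O(\beta_3)$ such that, as $\varepsilon:=1-\rho/R\downarrow0$,*
$$\rho\mu'(\rho)\sim\frac{A}{C\sqrt{2\varepsilon}},\qquad \mu(R)-\mu(\rho)\sim\frac AC\sqrt{2\varepsilon},$$
$$p(-\rho)=p(-R)+\mu(R)\,\varepsilon-\frac{2\sqrt2A}{3C}\,\varepsilon^{3/2}+o(\varepsilon^{3/2}).$$

**Theorem 6.** *There is an absolute constant $\beta_{**}\in\,]0,\beta_*/2]$ such that $\beta_4\le\beta_{**}$ implies, with the same $A$,*
$$b_n\sim(-1)^{n-1}\frac{A}{C\sqrt{2\pi}}\ n^{-5/2}R^{-n}\qquad(n\to\infty).$$

The proof of theorem 4 is in section 3. The other two proofs are in section 6.

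### 2.3 Examples

**Proposition 7.** *Let $m\in\{3,4\}$.*

1. *On $\mathbb Z^d$, let $f$ be the indicator of $\{0\}\cup\{\pm3^je_i:1\le i\le d,\ 0\le j<J\}$. If $d>2m$, then $\beta_m=O((dJ)^{-1/2})$.*
2. *Let $\phi\ge0$ be even, bounded and integrable, with $\int\phi>0$. On $\mathbb Z^d$, assume that its support generates $\mathbb Z^d$. Let $\alpha=2$, or let $\alpha\in\,]0,2[$ satisfy $\liminf_{x\to\infty}|x|^{d+\alpha}\phi(x)>0$. If $d>m\alpha$, then $\beta_m\to0$ as $T\to\infty$.*

The proof is in section 6.3. The table lists the resulting ranges.

| Gas | Theorem 5 | Theorem 6 |
|---|---|---|
| nearest neighbour hardcore gas ($J=1$) | $d$ large | $d$ large |
| hardcore gas with $J$ large | $d>6$ | $d>8$ |
| bounded potential, $T$ large | $d>6$ | $d>8$ |
| bounded potential with tail $\lvert x\rvert^{-d-\alpha}$, $T$ large | $d>3\alpha$ | $d>4\alpha$ |

In the first row, $2edR=1+O(d^{-1/2})$. The last row contains gases in dimensions one, two and three.

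By Dhar's identity [10], the nearest neighbour gas also counts the directed site animals on $\mathbb Z^d\times\mathbb N$ with steps $(\pm e_i,1)$. Their generating function is $\mu(t/(1+t))$. Hence it has a square-root singularity for large $d$.

### 2.4 Informal explanation and discussion

Let $C=1$. Dropping the factor $1-sf_x$ in (2) leaves the tree equation $\mu=\rho e^\mu$ behind the Kotecký–Preiss condition. It gives $\chi^{-1}=1-\mu$ and $\rho(\chi^{-2})'=-2\mu$. We derive the exact versions
$$\chi^{-1}=1-\mu-\hat\Pi(0),\qquad \rho(\chi^{-2})'=-2(\mu+V),$$
and show that $\hat\Pi(0)$ and $V$ stay small up to $\rho=R$.

Several tools come from other models. Laces are due to Brydges & Spencer [7]. The bootstrap and its trigonometric estimate follow [3, 25]. Hara & Slade [15] use a second expansion to extract a factor $\chi$ from a derivative. Theorem 4 is the analogue of a bound for branched polymers in [4], and our walk plays the role of the walk in [5].

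Theorems 5 and 6 need a small parameter, and we do not compute the least dimension for the nearest neighbour gas. For short-range gases in dimensions seven and eight, we obtain the asymptotics of $b_n$ only in averaged form, from theorem 5 and Karamata's theorem. For short-range gases with $d\le6$, only theorem 4 applies.

## 3 The walk representation

Dividing the reference measure by $C$ multiplies $\rho$, $R$, $\mu$ and $p$ by $C$. It leaves $\Psi$, $\chi$ and $G$ unchanged. Up to the end of section 6.2 we therefore assume that $C=1$. Thus $f=D$ is a probability density bounded by $1$. With $dk$ denoting the Plancherel measure, $\beta_m=\int|\hat f|^3(1-\hat f)^{-m}dk$.

A *marked walk* $\omega$ of length $n$ consists of points $\omega_0,\dots,\omega_n\in\mathcal P$ and marks $s_0,\dots,s_{n-1}\in[0,1]$. Put $v_i:=1-s_if_{\omega_i}$. In an environment $h$, let $h_j:=hv_0\cdots v_{j-1}$ and
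$$W_h(\omega):=\prod_{j=1}^n\rho f(\omega_j-\omega_{j-1})\,h_{j-1}(\omega_j)\,\Psi_{\omega_j}(h_j).$$
Integrals over walks run over all marks and all points except $\omega_0$.

**Lemma 8.** *The derivative $\partial_g\log\Psi_x(h)$ is the integral of $W_h$ over all marked walks from $x$ of all lengths $n\ge1$, with the single factor $h(\omega_n)$ in $h_{n-1}(\omega_n)$ replaced by $g(\omega_n)$.*

*Proof.* Let $v:=1-sf_x$. Differentiating (2) gives
$$\partial_g\log\Psi_x(h)=\int_0^1ds\int dy\ \rho f_x(y)\Psi_y(hv)\bigl[g(y)+h(y)\,(\partial_{gv}\log\Psi_y)(hv)\bigr].$$
Iterate this identity. The remainder after $n$ iterations is divisible by $\rho^{n+1}$. ∎

Let $G_n$ be the image of the weight $W_1$ on walks of length $n$ from $0$ under the endpoint map. It is an even measure, and $G_0=\delta$ is the unit mass at $0$. Lemma 8 gives $G=\sum_nG_n$.

By (1), forgetting the past of a walk increases the weight of its later steps. Hence
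$$G_{m+n}\preceq G_m*G_n,\qquad G_1\preceq\mu f,\qquad G-\delta\preceq\mu L,\quad\text{where } L:=f*G. \tag{3}$$
Splitting a walk at $r$ times gives
$$\sum_{n}(n+1)^rG_n\preceq r!\,G^{*(r+1)}. \tag{4}$$
The pinned series depends only on the product $\rho h$. Therefore lemma 8 with $g=h$ gives
$$\chi_y(h):=\rho\,\partial_\rho\log\bigl(\rho\Psi_y(h)\bigr)=\sum_{n\ge0}\int_{\omega_0=y}W_h(\omega)\ \preceq\ \chi. \tag{5}$$

*Proof of theorem 4.* We have $\rho\,\partial_\rho W_1=W_1\sum_{j=1}^n\chi_{\omega_j}(h_j)$. By (4) and (5), $\rho\chi'\preceq\chi^3$. The truncation $\chi_{[M]}$ of $\chi$ at order $M$ thus satisfies $\rho\chi_{[M]}'\le\chi_{[M]}^3$ for all $\rho>0$. For $\rho<R<\tilde\rho$, integration gives
$$\chi_{[M]}(\rho)^{-2}\le\chi_{[M]}(\tilde\rho)^{-2}+2\log(\tilde\rho/\rho).$$
Since $\log\Psi\succeq0$, the series $\Psi$, $\log\Psi$ and $\chi$ all have radius $R$. So $\chi_{[M]}(\tilde\rho)\to\infty$. Let $M\to\infty$ and then $\tilde\rho\downarrow R$. ∎

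## 4 The lace expansion

### 4.1 Arcs and laces

Fix a marked walk. For $j\ge1$ and $0\le i\le j$, the weight of step $j$ with memory back to time $i$ is
$$a_j^i:=\rho f(\omega_j-\omega_{j-1})\,(v_i\cdots v_{j-2})(\omega_j)\,\Psi_{\omega_j}(v_i\cdots v_{j-1}),$$
where empty products equal $1$. Thus $a_j^j=\mu f(\omega_j-\omega_{j-1})$. For $i<j$, let $c_j^i:=a_j^{i+1}-a_j^i\succeq0$. Then
$$W_1(\omega)=\prod_{j=1}^na_j^0=\prod_{j=1}^n\Bigl(a_j^j-\sum_{i=0}^{j-1}c_j^i\Bigr). \tag{6}$$

Expand the last product, and record each factor $-c_j^i$ by an *arc* $(i,j)$. At most one arc ends at each time $j$. A time $\tau\in\{1,\dots,n\}$ is a *cut* if no arc has $i<\tau<j$.

A *lace* of size $N\ge1$ is a sequence of arcs $(i_l,j_l)_{l=1}^N$ such that, with $j_0:=1$,
$$i_1=0,\qquad j_N=n,\qquad j_{l-1}\le i_{l+1}<j_l<j_{l+1}\quad(1\le l<N).$$
Its weight is
$$\prod_{l=1}^Nc_{j_l}^{i_l}\ \prod_{j<j_1}a_j^0\ \prod_{l=1}^{N-1}\prod_{j_l<j<j_{l+1}}a_j^{j_{l-1}}. \tag{7}$$
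Let $\Pi_N(x)\succeq0$ be the integral of (7) over all laces of size $N$ and all marked walks from $0$ to $x$. Let $\Pi:=\sum_{N\ge1}(-1)^N\Pi_N$.

**Proposition 9.** *As formal power series, $G=\delta+(\mu f+\Pi)*G$.*

*Proof.* Split a term of (6) at its first cut $\tau$. The factors after $\tau$ depend only on the increments and the marks from time $\tau$ onwards. Summing over them gives $G$. It remains to sum the terms whose first cut is $n$.

The term with $n=1$ and no arc gives $\mu f$. Every other such term has an arc from $0$. Define $(i_l,j_l)$ recursively as the arc with $i_l<j_{l-1}$ and $j_l$ maximal, and stop when $j_l=n$. If $j_l<n$, then $j_l$ is not a cut, whence $j_{l+1}>j_l$. The maximality of $j_l$ gives $i_{l+1}\ge j_{l-1}$. So the result is a lace.

A set of arcs yields a given lace if and only if it contains that lace and every further arc $(i,j)$ with $j_l<j<j_{l+1}$, $l\ge1$, has $i\ge j_{l-1}$. Arcs with $j<j_1$ are unrestricted. The sum over the permitted choices at each $j$ telescopes to the factor in (7). ∎

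### 4.2 Chords

Let $a(t)$ be $a_j^i$ with $v_i$ replaced by $1-t(1-v_i)$. Then $c_j^i=-\int_0^1a'(t)\,dt$. By the product rule and lemma 8, $-a'(t)$ is an integral over marked walks starting at $\omega_j$. We call these walks *chords*.

The chord of length zero comes from the factor $v_i(\omega_j)$. It is absent if $j=i+1$. Longer chords come from the pinned series.

Each point $y$ of a chord, including $\omega_j$, carries one factor $\rho\Psi_y(\cdot)$. The endpoint also carries a factor $1-v_i$. All remaining factors are non-negative and independent of $\rho$. By (1), the contribution to $c_j^i$ of the chords of length $\ell$ is
$$\preceq\ \mu f(\omega_j-\omega_{j-1})\,\bigl((1-v_i)*G_\ell\bigr)(\omega_j). \tag{8}$$
As $1-v_i\le f_{\omega_i}$, summation over $\ell$ gives
$$c_j^i\preceq\mu f(\omega_j-\omega_{j-1})\,L(\omega_j-\omega_i). \tag{9}$$
If $j=i+1$, then we may replace $L$ in (9) by $\mu f*L$.

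### 4.3 Ladders

For $N=1$, treat the cases $n=1$ and $n\ge2$ separately. By (3) and (9),
$$\Pi_1\preceq\mu^2f\cdot(f*L)+\mu^2(f*L)\cdot L\preceq2\mu^2L\cdot(f*L). \tag{10}$$

For $N\ge2$, split the walk at the times
$$0<i_2<j_1\le i_3<j_2\le\dots\le i_N<j_{N-1}<j_N.$$
The memory of each factor $a_j$ in (7) reaches back at least to the start of its segment. Shorten it to that time, and use (9) at the times $j_l$.

The segments $[j_l,i_{l+2}]$ are then bounded by $G$. The other $N+1$ segments have positive length and are bounded by $\mu L$. With $x_l:=\omega_{i_{l+1}}$ and $y_l:=\omega_{j_l}$, we obtain
$$\begin{aligned}\Pi_N(x)\preceq\mu^{N+1}\int\ &L(x_1)L(y_1)\prod_{l=1}^{N-2}G(x_{l+1}-y_l)L(y_{l+1}-x_l)\\&\times L(x-x_{N-1})L(x-y_{N-1})\prod_{l=1}^{N-1}L(y_l-x_l).\end{aligned} \tag{11}$$

The integral in (11) is the *ladder*. It has $3N-1$ factors, called *lines*. The lines $L(y_l-x_l)$ are the *rungs*. The other lines are the *rails*. They come in $N$ consecutive pairs, called *cells*.

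## 5 Bounding the ladders

For now, $0\le\rho<R$ is a real number. Let $F_{a,b}:=f^{*a}*G^{*b}$, so that $L=F_{1,1}$. These functions increase in $b$, and their suprema decrease in $a$. For a function or measure $F$, let
$$F^{[k]}(x):=(1-\cos(k\cdot x))F(x),\qquad \lambda(k):=1-\hat f(k)=\int f^{[k]}.$$
Let $\theta=\theta(\rho)$ be the least number such that
$$\|F_{3,3}\|_\infty\le\theta\qquad\text{and}\qquad\|F_{3,1}*G^{[k]}\|_\infty\le\theta\lambda(k)\ \text{ for all }k.$$
We often use the elementary inequality
$$1-\cos(t_1+\dots+t_m)\le m\sum_{i=1}^m(1-\cos t_i). \tag{12}$$

### 5.1 Basic estimates

**Proposition 10.** *There is an absolute constant $\theta_0\in\,]0,1]$ such that $\mu\le2$ and $\theta\le\theta_0$ imply*
$$\sum_N\int\Pi_N\lesssim\theta,\qquad\sum_N\int\Pi_N^{[k]}\lesssim\sqrt\theta\,\lambda(k).$$

*Proof.* *Step 1: a transfer operator.* By (3), $G^{*b}\le\delta+2b\,f*G^{*b}$. Therefore
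$$F_{a,b}\le f^{*a}+2b\,F_{a+1,b}. \tag{13}$$
In particular, $F_{2,3}\le f*f+6\theta$ and $\|F_{1,3}\|_\infty\lesssim1$.

Consider the positive operator $K\varphi:=F_{1,2}*(L\varphi)$ on bounded functions. We have $K1=F_{2,3}\lesssim1$ and
$$K^21\le K(f*f)+6\theta K1\lesssim\|F_{1,2}\|_\infty F_{3,1}(0)+\theta\lesssim\theta.$$
For small $\theta_0$, this gives $\|K^l\|\lesssim4^{-l}$ for all $l\ge0$.

Put $\varphi_l:=K^{l-1}F_{2,2}$. The operator $K$ is symmetric with respect to $L(x)\,dx$, and $\int L\varphi_1=F_{3,3}(0)\le\theta$. Hence
$$\|\varphi_l\|_\infty\lesssim4^{-l},\qquad\|L\varphi_l\|_1=\int L\varphi_1\,K^{l-1}1\lesssim\theta\,4^{-l}. \tag{14}$$

*Step 2: integrated ladders.* Let $N\ge2$ and $r_l:=(-1)^l(y_l-x_l)$, with $r_0=r_N=0$. Integrate the ladder over $x$, and over its other variables with the $r_l$ fixed. Each cell yields the convolution of its two rails. The integrated ladder thus equals
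$$\int\prod_{l=1}^NB_l(r_l-r_{l-1})\prod_{l=1}^{N-1}L(r_l)\,dr_l, \tag{15}$$
where $B_1=B_N=F_{2,2}$ and the inner cells have $B_l=F_{1,2}$. We need three modifications of (15).

- Replacing an inner $B_l$ by $B$ gives $\int(L\varphi_{l-1})\cdot\bigl(B*(L\varphi_{N-l})\bigr)$.
- Replacing $B_1$ or $B_N$ by $B$ gives $\int BL\varphi_{N-1}$.
- Replacing rung $l$ by $\tilde L$ gives $\int\varphi_l\tilde L\varphi_{N-l}$.

By (14), the value after replacing one cell by $B$ is
$$\lesssim\|B\|_\infty\,\theta\,4^{-N}\ \text{ for every cell},\qquad\lesssim\|B\|_1\,\theta\,4^{-N}\ \text{ for an inner cell}. \tag{16}$$
Hence $\int\Pi_N\lesssim\theta\,2^{-N}$ for $N\ge2$. By (10), $\int\Pi_1\lesssim F_{3,2}(0)\le\theta$. This proves the first claim.

*Step 3: weighted ladders.* Fix $k$ and write $\lambda:=\lambda(k)$. By (13), $L\le f+2f*f+4F_{3,1}$. With (12), this gives
$$L^{[k]}\lesssim f^{[k]}+f^{[k]}*f+f^{[k]}*F_{2,1}+f^{*3}*G^{[k]}. \tag{17}$$
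Convolve (17) with $G$. Use $G\le\delta+2L$ on the first term and the definition of $\theta$ on the last. Then convolve once more with $f$. We obtain
$$L^{[k]}*G\lesssim f^{[k]}+\lambda,\qquad G^{[k]}*L\le2L^{[k]}*L\lesssim\lambda.$$

There is a path from $0$ to $x$ which uses one rail of each cell. Distribute $1-\cos(k\cdot x)$ along this path by (12), and apply (16). For $N\ge2$, this gives $\int\Pi_N^{[k]}\lesssim N^22^{-N}\theta\lambda$.

For $N=1$, the bounds (10), (13) and (17) give
$$\int\Pi_1^{[k]}\lesssim\int L^{[k]}F_{2,1}\lesssim\int f^{[k]}\cdot(f*f)+\theta\lambda.$$
By (12), $(f*f)^{[k]}\le4f^{[k]}*f\le4\lambda$. The Cauchy–Schwarz inequality now yields
$$\int f^{[k]}\cdot(f*f)\le\Bigl(\int f\cdot(f*f)\Bigr)^{1/2}\Bigl(\int f^{[k]}\cdot(f*f)^{[k]}\Bigr)^{1/2}\le2\sqrt\theta\,\lambda.\qquad∎$$

### 5.2 Uniform bounds

**Proposition 11.** *If $\beta_3$ is small enough, then all $\rho<R$ satisfy $\mu\le3/2$, $\theta\lesssim\beta_3$ and $0<\hat G\le8/\lambda$.*

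*Proof.* We first show that $\theta$ is continuous. Write $|G_n|$ for the mass of $G_n$. By (3), (4) and (12),
$$\int G^{[k]}\le\mu\lambda(k)\sum_{a,b\ge0}(a+b+1)|G_a||G_b|\le2\mu\chi^3\lambda(k).$$
Also $\|F_{3,b}\|_\infty\le\chi^b$. So $\theta$ is finite on $[0,R[$. As a supremum of power series with non-negative coefficients, it is convex and non-decreasing. Hence it is continuous.

At $\rho=0$ we have $\mu=0$ and $\theta\le\int|\hat f|^3\le8\beta_3$. By continuity, it suffices to derive the claimed bounds from the weaker bounds $\mu\le2$ and $\theta\le\theta_0$. We decrease $\theta_0$ where needed.

Let $I:=\mu f+\Pi$. Propositions 9 and 10 give $\hat G=1/(1-\hat I)$. Therefore
$$\chi^{-1}=1-\mu-\hat\Pi(0),\qquad\hat G(k)^{-1}=\chi^{-1}+\bigl(\mu+O(\sqrt\theta)\bigr)\lambda(k). \tag{18}$$
The first equation gives $\mu\le1+O(\theta)\le3/2$. If $\mu\ge1/2$, then the second gives $\hat G^{-1}\ge\chi^{-1}+\lambda/4$. If $\mu<1/2$, then $1-\hat I\ge1/4\ge\lambda/8$. In both cases $0<\hat G\le8/\lambda$. Fourier inversion gives $\|F_{3,3}\|_\infty\lesssim\beta_3$.

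For the second part of $\theta$, fix $k$. Write $\hat G_0:=\hat G(q)$ and $\hat G_\pm:=\hat G(q\pm k)$. Then $\hat G_\pm^{-1}=\hat G_0^{-1}+u\pm u'$, where
$$u:=\int I(x)\cos(q\cdot x)(1-\cos(k\cdot x))\,dx,\qquad u':=\int I(x)\sin(q\cdot x)\sin(k\cdot x)\,dx.$$
We have $\int|I|^{[k]}\le3\lambda(k)$. Hence $|u|\le3\lambda(k)$ and, by Cauchy–Schwarz, $u'^2\le36\lambda(k)\lambda(q)$. The Fourier transform of $G^{[k]}$ at $q$ is
$$\hat G_0-\tfrac12(\hat G_++\hat G_-)=\tfrac u2\,\hat G_0(\hat G_++\hat G_-)-u'^2\,\hat G_0\hat G_+\hat G_-.$$

Put $E:=|\hat f|/\lambda$. Then $\int E^3=\beta_3$, $1/\lambda\le1+E$ and $|\hat f|\le\min\{1,2E\}$. Up to a constant, $\|F_{3,1}*G^{[k]}\|_\infty$ is bounded by $\lambda(k)$ times a sum of three integrals of the form
$$\int\hat f^{\,2}E\,(1+E')(1+E''),$$
where $E'$ and $E''$ are translates of $E$. By Hölder's inequality, each of them is $O(\beta_3)$. Thus $\theta\lesssim\beta_3$. For small $\beta_3$ this gives $\theta\le\theta_0/2$, which closes the bootstrap. ∎

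From now on, $\beta_3$ is small. For a power series $Q=\sum_n Q_n\rho^n$, let $\|Q\|_R:=\sum_n|Q_n|R^n$. This norm is submultiplicative. By monotone convergence as $\rho\uparrow R$,
$$\|\mu\|_R\le3/2,\qquad\sum_N\|\hat\Pi_N(0)\|_R\lesssim\beta_3. \tag{19}$$

### 5.3 The size of a ladder

Insert the chord representation of section 4.2 into (7). This gives an exact formula
$$\hat\Pi_N(0)=\int w(\kappa)\,d_N\kappa,\qquad w(\kappa):=\prod_{y\in\kappa}\rho\Psi_y(h_y). \tag{20}$$
A *configuration* $\kappa$ consists of a lace, a marked walk, and an interpolation parameter and a chord for each arc of the lace. The measure $d_N\kappa$ is non-negative and does not depend on $\rho$.

The product in (20) runs over the non-initial points of the walk and of the chords, with multiplicity. We write $|\kappa|$ for their number. Each environment $h_y$ is a product of at most $|\kappa|$ functions of the form $1-sf_x$.

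**Lemma 12.** *Let $r\in\{1,2\}$ and let $\beta:=\beta_{2+r}$ be small enough. Then*
$$\sum_N\int|\kappa|^r\,\|w(\kappa)\|_R\,d_N\kappa\lesssim\beta.$$

*Proof.* By monotone convergence, it suffices to bound the sum with $w(\kappa)$ evaluated at $\rho<R$.

Each line in (10) and (11) contains exactly one factor $G$. Let $\ell$ be the length of the walk represented by this factor. By (3) and (8), the bounds (10) and (11) hold for each choice of these lengths separately. Moreover, $|\kappa|\le\sum_{\text{lines}}(\ell+1)$. Hence
$$|\kappa|^r\le(3N)^{r-1}\sum_{\text{lines}}(\ell+1)^r.$$
By (4), it suffices to show that the integrated ladder is $O(\beta4^{-N})$ after any one of its lines is convolved with $G^{*r}$.

Proposition 11 gives $\|F_{3,2+r}\|_\infty\lesssim\beta$. This settles $N=1$. By (13), it also gives $\|F_{1,2+r}\|_\infty\lesssim1$. So (16) settles the rails.

For rung $l$, we must bound $\int\varphi_lF_{1,1+r}\varphi_{N-l}$. Let $q:=3$ if $r=1$, and $q:=2$ if $r=2$. The Hausdorff–Young inequality gives
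$$\|F_{2,2}\|_3\le\|\hat f^{\,2}\hat G^2\|_{3/2}\lesssim\beta_3^{2/3},\qquad\|F_{2,2}\|_2\lesssim\beta_4^{1/2}.$$
So $\|\varphi_1\|_q\lesssim\sqrt\beta$, and (13) gives $\|F_{1,2}\|_q\lesssim1$. Young's inequality and (14) then give $\|\varphi_l\|_q\lesssim\sqrt\beta\,4^{-l}$ for all $l$. Apply Hölder's inequality with exponents $(3,3,3)$ if $r=1$, and $(2,\infty,2)$ if $r=2$. ∎

### 5.4 Escaping from an environment

**Lemma 13.** *Let $h$ be a product of $m\ge1$ functions of the form $1-sf_x$. Then $\chi_y(h)=V_{y,h}\,\chi$ for a power series with $\|V_{y,h}\|_R\lesssim m$. Moreover, $0\le V_{y,h}\le1$ on $[0,R]$.*

*Proof.* Put $v_{-1}:=h$, so that $W_h=\prod_ja_j^{-1}$. Repeat the expansion of section 4.1, allowing arcs from time $-1$ and cuts at time $0$. The part after the first cut sums to $\chi$. If the first cut is $0$, then the part before it contributes $1$.

Otherwise there is an arc from $-1$. Extract the lace with $i_1=-1$ and $j_0=0$. This gives
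$$V_{y,h}=1+\sum_{N\ge1}(-1)^N\pi_N,$$
where $\pi_N$ is the integral of (7) with $a_j^{-1}$ in place of $a_j^0$ for $j<j_1$.

We have $1-h\le\sum_xf_x$, where the sum runs over the $m$ centres. The bound (8) applies to the arc $(-1,j_1)$ and gives
$$c_{j_1}^{-1}\preceq\mu f(\omega_{j_1}-\omega_{j_1-1})\sum_xL(\omega_{j_1}-x).$$
Thus $\pi_1\le\mu\sum_xF_{2,2}(x-y)\lesssim m$ for $\rho<R$.

For $N\ge2$, only the first cell of the ladder changes. Its rails become $G(x_1-y)$ and $\sum_xL(y_1-x)$. Their convolution is a sum of $m$ translates of $F_{1,2}$. By (16), $\pi_N\lesssim m2^{-N}$. Monotone convergence gives the bound on the norm.

The last claim follows from (5) and continuity. ∎

## 6 Proof of the theorems

### 6.1 The singularity

*Proof of theorem 5.* Part 2 is (18). By theorem 4, $\chi^{-1}\to0$ as $\rho\uparrow R$. So (18) and (19) give $\mu(R)=1+O(\beta_3)$. By (2),
$$\log\Psi=\int a_1^0=\mu-\int c_1^0,\qquad 0\le\int c_1^0\le\hat\Pi_1(0)\lesssim\beta_3.$$
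Hence $\Psi(R)=e+O(\beta_3)$ and $R=\mu(R)/\Psi(R)=e^{-1}+O(\beta_3)$.

For $|z|\le R$, the finite volume cluster expansion is dominated term by term by the volume times $\sum_n|b_n|R^n<\infty$. Likewise, the reduced correlation is dominated by $\Psi(R)$. This proves part 1.

For part 3, differentiate (20). By (5) and lemma 13,
$$\rho\,\partial_\rho\hat\Pi(0)=V\chi,\qquad V:=\sum_{N\ge1}(-1)^N\int w(\kappa)\sum_{y\in\kappa}V_{y,h_y}\,d_N\kappa. \tag{21}$$
On $[0,R]$, the integrand is continuous in $\rho$ and bounded by $|\kappa|\,\|w(\kappa)\|_R$. Lemma 12 with $r=1$ therefore justifies the differentiation for $\rho<R$. By dominated convergence, it also shows that $V$ is continuous on $[0,R]$, with $|V|\lesssim\beta_3$.

Now differentiate the first equation in (18) and use $\rho\mu'=\mu\chi$. We get $\rho(\chi^{-1})'=-(\mu+V)\chi$, that is,
$$\rho\,(\chi^{-2})'=-2(\mu+V). \tag{22}$$
As $\chi^{-2}$ vanishes at $R$, it follows that $\chi^{-2}\sim2(\mu(R)+V(R))\,\varepsilon$. Hence
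$$\rho\mu'=\mu\chi\sim\frac A{\sqrt{2\varepsilon}},\qquad A:=\frac{\mu(R)}{\sqrt{\mu(R)+V(R)}}=1+O(\beta_3).$$
One integration gives the asymptotics of $\mu$. A second one, using $\rho\,\partial_\rho\,p(-\rho)=-\mu$, gives those of the pressure. ∎

### 6.2 The coefficients

*Proof of theorem 6.* Lemma 13 and lemma 12 with $r=2$ show that the series $V$ in (21) satisfies $\|V\|_R\lesssim\beta_4$. It has no constant term. Put $\zeta:=\rho/R$ and
$$U(\zeta):=2R\Bigl(\Psi+\frac V\rho\Bigr)=\sum_{m\ge0}u_m\zeta^m.$$
Then $\sum_m|u_m|<\infty$.

For complex $|\rho|\le R$ we have $|\log\Psi|\le\mu(R)\le1.1$. So $\operatorname{Re}\Psi\ge e^{-1.1}\cos(1.1)>0.1$. For small $\beta_4$, it follows that $\operatorname{Re}U>0$ on the closed unit disc.

Integrating (22) gives
$$\chi^{-2}=(1-\zeta)\,Y(\zeta),\qquad Y(\zeta):=\int_0^1U\bigl(\zeta+t(1-\zeta)\bigr)dt=\sum_{j\ge0}\zeta^j\sum_{m\ge j}\frac{u_m}{m+1}.$$
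The integral formula shows that $\operatorname{Re}Y>0$ on the closed unit disc.

Let $\mathcal A$ be the set of series $\sum_jq_j\zeta^j$ with $\sum_j|q_j|<\infty$ and $\sup_jj|q_j|<\infty$. By the product rule, it is an algebra. The coefficient formula shows that $Y\in\mathcal A$.

By the Wiener–Lévy theorem, $Y^{-1/2}$ and $Y^{-3/2}$ have summable coefficients. Therefore $(Y^{-1/2})'=-\frac12Y^{-3/2}Y'$ has bounded coefficients, and $Y^{-1/2}\in\mathcal A$.

Put $Q:=\mu Y^{-1/2}$. Then
$$\sum_nn^2|b_n|R^n\zeta^n=\rho\mu'=\mu\chi=Q(\zeta)\,(1-\zeta)^{-1/2}. \tag{23}$$
Since $Q$ has summable coefficients, the series (23) has bounded coefficients. Hence $\mu\in\mathcal A$, and so $Q=\sum_jq_j\zeta^j\in\mathcal A$.

Let $\gamma_n\sim(\pi n)^{-1/2}$ be the coefficients of $(1-\zeta)^{-1/2}$. Fix $\eta\in\,]0,1/2[$ and consider $\sqrt{\pi n}\sum_{j\le n}q_j\gamma_{n-j}$. By dominated convergence, the part with $j\le(1-\eta)n$ tends to $Q(1)$. For large $n$, the remaining part is $O(\sqrt\eta\,\sup_jj|q_j|)$. Letting $\eta\downarrow0$ gives
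$$n^2|b_n|R^n\sim\frac{Q(1)}{\sqrt{\pi n}}.$$
Finally, $Y(1)=2(\mu(R)+V(R))$, whence $Q(1)=A/\sqrt2$. Restoring $C$ as in section 3 completes the proof. ∎

### 6.3 The examples

*Proof of proposition 7.* *Part 1.* Let $M:=dJ$, let $k$ be uniform on $[-\pi,\pi]^d$, and put $S:=\sum_{i,j}\cos(3^jk_i)$. Then $C=2M+1$ and $\hat D=(1+2S)/C$.

Every non-empty product of distinct terms of $S$ has mean zero. Together with $e^{t\cos x}\le\cosh t+\sinh t\cos x$, this gives $\mathbb Ee^{tS}\le e^{Mt^2/2}$. Hence each fixed $L^q$ norm of $\hat D$, with $q<\infty$, is $O(M^{-1/2})$.

Next, $1-\hat D$ is at least $2/3$ times the average of the terms $1-\cos(3^jk_i)$. Group these terms by $j$ and by sets of $2m+1$ coordinates. This writes the average as a convex combination of random variables, each distributed as
$$Z:=\frac1{2m+1}\sum_{i=1}^{2m+1}(1-\cos k_i).$$
By Jensen's inequality, $\mathbb E(1-\hat D)^{-m-1/4}\lesssim\mathbb EZ^{-m-1/4}<\infty$. Hölder's inequality now gives $\beta_m\lesssim M\cdot M^{-3/2}$.

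*Part 2.* For $T\ge\sup\phi$ we have $\phi/(2T)\le f\le\phi/T$. So $C\le T^{-1}\int\phi$, and $D$ lies within a factor $2$ of $\phi/\int\phi$.

Uniformly in such $T$, the integral $\int\hat D^2$ is therefore bounded, and $1-\hat D(k)\ge c\min\{|k|^\alpha,1\}$ for some $c=c(\phi)>0$. If $d>m\alpha$, then $\beta_m/C$ stays bounded as $T\to\infty$. Hence $\beta_m\to0$. ∎
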